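\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Om}{\Omega}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bt}{\boldsymbol{\theta}}
\newcommand{\bo}{\boldsymbol{\omega}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{Assumption}[theorem]{Assumption}

\begin{document}

\begin{center}
{\bf\LARGE Unique determination of planar obstacles\\[6pt] from a finite set of incident/scattering directions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
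\vspace{0.4cm}

\noindent\textbf{Abstract.}
We study the scattering of acoustic waves by a sound soft or sound hard obstacle in the plane, when emitters and receivers are available in finitely many directions only. We prove that such measurements, known on an arbitrary interval of wavenumbers, determine the obstacle. Two emitter/receiver pairs suffice for every connected Lipschitz obstacle, provided that the angle between their bisectors is an irrational multiple of $\pi$. No finite configuration with commensurable bisectors suffices. Obstacles with at most $m$ components are determined by $135\,m^2$ directions. For a generic connected sound soft obstacle, the echo in a single direction is enough, up to two unavoidable symmetries. Finally, we show that the echo of a non trivial penetrable inclusion cannot vanish on an interval of wavenumbers, whatever the sign of the contrast. The proofs treat the logarithm of the wavenumber as an independent variable.

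\section{Introduction}

Consider an impenetrable obstacle $\D$ in a homogeneous acoustic medium. A distant observer sends plane waves and records the far field patterns of the scattered fields. The first question of inverse scattering is whether these measurements determine $\D$. The answer is positive if all incident and scattering directions are available at one wavenumber. This is Schiffer's theorem for sound soft obstacles \cite{LP}, and it was extended to sound hard ones in \cite{KK}. With one incident wave and all scattering directions, uniqueness holds for small sound soft obstacles \cite{CS} and for polyhedral ones \cite{AR}; see \cite{LLO} for a recent account. High frequency backscattering in all directions determines a smooth convex obstacle \cite{Maj}. In each of these results, at least one direction ranges over a continuum.

An actual device has finitely many emitters and receivers. Bonnet-Ben Dhia, Chesnel and Nazarov \cite{BCN} studied this situation, in which the data at the wavenumber $k$ form an $N\times N$ relative scattering matrix. At a fixed $k$, they constructed penetrable inclusions for which this matrix is null. They also proved that for an obstacle, or for an inclusion satisfying sign conditions, the matrix is invertible outside a discrete set of wavenumbers. Thus, by varying the frequency, one can \emph{detect} an obstacle with finitely many directions. Can one \emph{identify} it? The leading order of geometrical optics suggests a negative answer, since for a convex obstacle each emitter/receiver pair sees only one specular point. Reconstruction from few measurements has been studied in classes described by finitely many parameters (see e.g.\ \cite{LL,APSS}). For general shapes, we know of no uniqueness result in which the incident and the scattering directions are both finite in number.

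In this article we show that in the plane the answer is positive. Two scalar functions of $k$, for instance the echoes in two directions, determine any connected Lipschitz obstacle and its boundary condition (Theorem \ref{thConnected}). No convexity, symmetry or bound on the size is required. The angle between the two directions has to be an irrational multiple of $\pi$, and this condition is necessary (Proposition \ref{prSharp}). An obstacle with several components is determined by a number of directions which depends only on a bound for the number of components (Theorem \ref{thSeveral}). A single echo determines a generic connected sound soft obstacle, up to the isometries which always preserve this echo (Theorem \ref{thSingle}).

The mechanism is as follows. In two dimensions, the far field pattern is a function of $k$ and of $\log k$. We show that it determines this function when the two variables are made independent. Giving the second variable the size $k^{-2j}$ then isolates the multipoles of order $j$, and these yield two new coefficients of the exterior conformal map for each $j$. Several ingredients are classical. The logarithmic structure at low frequency and the relations between the sheets of the scattering matrix are studied in \cite{CD,CH}. The idea of recovering a conformal map from low frequency data, there with all scattering directions, goes back to \cite{CK80,Har}. Its coefficients are computed from polarization tensors and Faber polynomials in \cite{KLL,CKL}. Our use of the Schottky double is close in spirit to \cite{Bell}. The new point is that the necessary information can be extracted from finitely many directions.

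The notation is introduced in Section \ref{secSetting}. In Section \ref{secLow}, we separate $k$ from $\log k$ and list the quantities that one pair of directions determines. Section \ref{secDet} contains the uniqueness theorems and the counterexample for commensurable directions. Section \ref{secOne} deals with a single direction. There we also remove the sign conditions of \cite{BCN} for planar penetrable inclusions when $N=1$ and only the refractive index varies, and we close with open questions.

\section{Setting}\label{secSetting}

We identify $\bx=(x_1,x_2)\in\R^2$ with $z=x_1+ix_2=re^{i\vartheta}$ and set $\bt_\alpha=(\cos\alpha,\sin\alpha)$. An \emph{obstacle} is a non empty bounded open set $\D$ with Lipschitz boundary $\Gamma$ such that $\Om:=\R^2\setminus\overline{\D}$ is connected. Its components $\D_i$ are Jordan domains with disjoint closures, and $\nu$ is the unit normal pointing out of $\D$. Each obstacle has a \emph{type}, sound soft or sound hard. For $k>0$ and the incident field $u_\beta=e^{ik\bt_\beta\cdot\bx}$, we consider the problem
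\[
\begin{array}{|l}
\mbox{Find }u=u_\beta+u_{\rm s}\in H^1_{\rm loc}(\overline{\Om})\mbox{ such that }\Delta u+k^2u=0\mbox{ in }\Om,\\[3pt]
u=0\mbox{ on }\Gamma\mbox{ (sound soft)}\quad\mbox{or}\quad\partial_\nu u=0\mbox{ on }\Gamma\mbox{ (sound hard)},\\[3pt]
\lim_{r\to+\infty}\sqrt r\,(\partial_ru_{\rm s}-iku_{\rm s})=0.
\end{array}
\]
It has a unique solution, and $u_{\rm s}=e^{ikr}r^{-1/2}(u_{\rm s}^\infty(\bx/r,\bt_\beta)+O(1/r))$ at infinity \cite{CK,McL}. We call
\[
f_{\alpha\beta}(k):=-e^{-i\pi/4}\sqrt{8\pi k}\;u_{\rm s}^\infty(-\bt_\alpha,\bt_\beta)
\]
the \emph{signal} of the pair $(\alpha,\beta)$, and $f_{\alpha\alpha}$ the \emph{echo} in the direction $\bt_\alpha$. By reciprocity, $f_{\alpha\beta}=f_{\beta\alpha}$. For $N$ distinct directions with angles $\alpha_1,\dots,\alpha_N$, the relative scattering matrix $\mathscr B(k)$ of \cite{BCN} has the entries $f_{\alpha_n\alpha_{n'}}(k)$, up to a known factor.

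Signals are real analytic on $(0;+\infty)$ (see \cite{Mel} and \cite[\S3.1]{BCN}). We fix a set $\mathcal I\subset(0;+\infty)$ with an accumulation point in $(0;+\infty)$, for example an interval. Two obstacles \emph{have the same signal} for $(\alpha,\beta)$ if the functions $f_{\alpha\beta}$ agree on $\mathcal I$, and hence for all $k>0$. To a pair we associate
\[
\sigma=(\alpha+\beta)/2,\qquad\eta=(\alpha-\beta)/2,\qquad\mbox{so that }\ \bt_\alpha+\bt_\beta=2\cos\eta\;\bt_\sigma .
\]
We call $\sigma$ the \emph{bisector} of the pair. The case $\cos\eta=0$ is that of forward scattering.

\begin{Assumption}\label{ass}
The pairs $(\alpha,\beta)$ and $(\alpha',\beta')$ satisfy $\cos\eta\ne0$, $\cos\eta'\neq0$ and $\sigma-\sigma'\notin\pi\mathbb Q$.
\end{Assumption}

\noindent This covers two echoes, as well as one emitter with two receivers. Objects attached to a second obstacle $\tilde\D$ carry a tilde, and $R$ is a fixed number larger than the diameters of $\D$ and $\tilde\D$. The pairing $\langle\cdot,\cdot\rangle$ on $\Gamma$ and the transposition $\top$ involve no complex conjugation.

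\section{Information contained in one signal}\label{secLow}

\subsection{Isolating the logarithm}

Set $v_0=J_0(kr)$, $h_0=1$ and, for $l\ge1$,
\[
v_l=\sqrt2\,J_l(kr)\,(\cos l\vartheta,\sin l\vartheta),\qquad h_l=\frac{\sqrt2}{2^l\,l!}\,(\re z^l,\im z^l).
\]
The function $k^{-l}v_l$ is entire and even in $k$, and equals $h_l$ at $k=0$. For $|k|\le1$, its $\mathscr C^1$ norm on a fixed bounded set is at most $C^{l+1}/l!$. Let $V_k$ map a sequence $(c_l)$ to $\sum_lc_l\cdot v_l$. Let $e_\alpha$ be the sequence with terms $1$ for $l=0$ and $i^l\sqrt2\,(\cos l\alpha,\sin l\alpha)$ for $l\ge1$. The classical addition theorems read
\begin{equation}\label{addition}
u_\alpha=V_ke_\alpha,\qquad J_0(k|\bx-\by|)=\sum_{l\ge0}v_l(\bx)\cdot v_l(\by).
\end{equation}
The Green's function splits as
\begin{equation}\label{split}
\frac i4H_0^{(1)}(kr)=G_k^0(r)+\tau(k)J_0(kr),\qquad\tau(k)=\frac i4-\frac1{2\pi}\Big(\log\frac{kR}2+\gamma_{\rm E}\Big).
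\end{equation}
Here $\gamma_{\rm E}$ is Euler's constant, $G_k^0$ is entire and even in $k$, and $G_0^0(r)=\frac1{2\pi}\log(R/r)$.

Let $S_k:H^{-1/2}(\Gamma)\to H^{1/2}(\Gamma)$ be the single layer operator. Let $N_k:H^{1/2}(\Gamma)\to H^{-1/2}(\Gamma)$ be the opposite of the normal derivative of the double layer potential. We write $S_k^0$, $N_k^0$ for the same operators with the kernel $G_k^0$; they are entire and even in $k$. We use the following standard facts \cite[Chap.~8--9]{McL}. The operators $S_k$ and $N_k$ are invertible for small $k>0$. The operator $S_0^0$ is coercive, because $R>\operatorname{diam}\D$. The kernel of $N_0^0$ is the space $H_0$ of locally constant functions, and $N_0^0$ is coercive on the space $H_1$ of functions with zero mean on each $\partial\D_i$. Finally, Maue's formula holds, the prime denoting the tangential derivative:
\begin{equation}\label{maue}
\langle N_k^0\varphi,\chi\rangle=\langle S_k^0\varphi',\chi'\rangle-k^2\langle S_k^0(\nu\varphi),\nu\chi\rangle .
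\end{equation}
On harmonic polynomials we define a symmetric bilinear form by
\[
\m(p,p')=\langle(S_0^0)^{-1}p,p'\rangle\ \mbox{ (soft)},\qquad\m(p,p')=-\langle(N_0^0|_{H_1})^{-1}\partial_\nu p,\partial_\nu p'\rangle\ \mbox{ (hard)}.
\]
On real polynomials, the first form is positive definite. The second one vanishes on constants and is negative definite modulo constants.

We split sequences into \emph{blocks}. In the soft case, block $l$ corresponds to $h_l$. In the hard case the same is true for $l\ge2$, but $h_0$ and $h_1$ are merged into a block of size three, numbered $1$, and block $0$ is empty. We denote by $\pi_l$ the projector on block $l$ (zero if there is no such block), and we set $e_{\alpha,l}=\pi_le_\alpha$ and $E=\sum_lk^l\pi_l$. Note that $Ee_\alpha\in\ell^2$ for $|k|<1$.

\begin{lemma}\label{lemFact}
There are $k_0\in(0;1)$ and a bounded holomorphic family $M(k)=M+kM^{(1)}+k^2M^{(2)}+\dots$, $|k|<k_0$, of symmetric operators on $\ell^2$ such that $f_{\alpha\beta}(k)=F_{\alpha\beta}(k,\tau(k))$ for $0<k<k_0$, where
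\begin{equation}\label{defF}
F_{\alpha\beta}(k,\tau):=(Ee_\alpha)^\top M(k)\,(I+\tau E^2M(k))^{-1}Ee_\beta .
\end{equation}
In the soft case, $M(k)$ is even and $M$ is the matrix of $\m$ in the basis $(h_l)$. In the hard case, $M$ is the matrix of $\m$ except that its $(h_0,h_0)$ entry is the area $|\D|$. Moreover, the only non zero entries of $M^{(1)}$ couple $h_0$ with another basis function.
\end{lemma}

\begin{proof}
Represent $u_{\rm s}$ by a single layer potential in the soft case and by a double layer potential in the hard case. This gives respectively $f_{\alpha\beta}=\langle S_k^{-1}u_\beta,u_\alpha\rangle$ and $f_{\alpha\beta}=-\langle N_k^{-1}\partial_\nu u_\beta,\partial_\nu u_\alpha\rangle$. By (\ref{addition}) and (\ref{split}),
\[
S_k=S_k^0+\tau(k)V_kV_k^\top,\qquad-N_k=-N_k^0+\tau(k)(\partial_\nu V_k)(\partial_\nu V_k)^\top .
\]
In the soft case, put $T_k=S_k^0$ and define $W_k$ by $W_kE=V_k$. Both are holomorphic and even, and $T_0$ is invertible.

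In the hard case, let $Z_k$ act as $1/k$ on $H_0$ and as the identity on $H_1$. Put $T_k=-Z_k^\top N_k^0Z_k$ and $W_kE=Z_k^\top\partial_\nu V_k$. By (\ref{maue}), $T_k$ is holomorphic at $0$, and $T_0$ is block diagonal with respect to $H_0\oplus H_1$. It equals $-N_0^0$ on $H_1$. In the basis $(1_{\partial\D_i})$ of $H_0$ it has the entries
\[
\langle S_0^0(\nu1_{\partial\D_i}),\nu1_{\partial\D_{i'}}\rangle=\delta_{ii'}|\D_i|,
\]
by the divergence theorem. Hence $T_0$ is invertible. Since $\int_{\partial\D_i}\partial_\nu v_l=-k^2\int_{\D_i}v_l$ and $\partial_\nu v_0=O(k^2)$, the operator $W_k$ is holomorphic at $0$. The column of $W_0$ associated with $h_0$ is $((-|\D_i|)_i,0)$. For $l\geq1$, the columns associated with $h_l$ are $(0,\partial_\nu h_l)$.

In both cases we have obtained
\[
f_{\alpha\beta}(k)=\langle(T_k+\tau(k)W_kE^2W_k^\top)^{-1}W_kEe_\beta,\,W_kEe_\alpha\rangle .
\]
Set $M(k)=W_k^\top T_k^{-1}W_k$. The operator $T_k+\tau W_kE^2W_k^\top$ is invertible if and only if $I+\tau E^2M(k)$ is, and then $W_k^\top(T_k+\tau W_kE^2W_k^\top)^{-1}W_k=M(k)(I+\tau E^2M(k))^{-1}$. This proves (\ref{defF}), and $M$ is read from $T_0$ and $W_0$. In the hard case, $EM(k)E=-(\partial_\nu V_k)^\top(N_k^0)^{-1}\partial_\nu V_k$, and $v_l$ has the parity of $l$ in $k$. Therefore the entries of $M(k)$ which couple $h_0$ with another basis function are odd, and all the others are even.
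\end{proof}

\subsection{The logarithm as an independent variable}

\begin{lemma}\label{lemLog}
Let $F$ and $\tilde F$ be two functions of the form (\ref{defF}), where $M(k)$ and $\tilde M(k)$ are bounded and holomorphic for $|k|<k_0<1$. If $F(k,\tau(k))=\tilde F(k,\tau(k))$ for small $k>0$, then $F(k,\tau)=\tilde F(k,\tau)$ for all $|k|<k_0$ and $\tau\in\C$ at which both sides are defined.
\end{lemma}

\begin{proof}
The $n$-th singular value of $E^2M(k)$ is at most $Ck_0^{n-1}$. Hence the Fredholm determinants
\[
\mathfrak d=\det(I+\tau E^2M(k)),\qquad\mathfrak n=\det\big(I+\tau E^2M(k)+(Ee_\beta)(Ee_\alpha)^\top M(k)\big)
\]
are holomorphic on $\{|k|<k_0\}\times\C$, and $\mathfrak n=\mathfrak d\,(1+F)$. We have $|\det(I+A)|\le\prod_n(1+s_n(A))$, where the $s_n(A)$ are the singular values \cite{Sim}, and a perturbation of rank one shifts these by at most one index. So $\mathfrak d$ and $\mathfrak n$ are bounded by $C\exp(C\log^2(2+|\tau|))$. The function $H=\mathfrak n\tilde{\mathfrak d}-\tilde{\mathfrak n}\mathfrak d$ satisfies a bound of the same form.

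Write $k=e^\zeta$, so that $\tau(k)$ is an affine function of $\zeta$. Then $H(k,\tau(k))$ is holomorphic in the half plane $\re\zeta<\log k_0$ and vanishes on a real half line. So it vanishes identically. Replacing $\zeta$ by $\zeta+2i\pi n$, we find
\[
H(k,\tau(k)-in)=0\qquad\mbox{for all }n\in\mathbb Z,\ 0<k<k_0 .
\]
By Jensen's formula, a non zero entire function with the above growth has $O(\log^2t)$ zeros in the disk $|\tau|\le t$. Hence $H(k,\cdot)=0$ for $0<k<k_0$, and $H=0$ by analyticity.
\end{proof}

\subsection{Selecting the multipoles of a given order}

We are now free to let $\tau$ grow like a negative power of $k$. Let $M_{\le j}$ be the restriction of $M$ to the blocks $l\le j$. It is invertible, by the sign properties of $\m$. Let $\Sigma_j$ be the Schur complement of $M_{\le j-1}$ in $M_{\le j}$, and for $s\in\C$ set
\[
Q_j=(M_{\le j}+s\pi_j)^{-1},\qquad\mbox{so that }\ \pi_jQ_j\pi_j=(\Sigma_j+s)^{-1}.
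\]
These finite matrices are extended by zero to the other blocks. We introduce the rational functions
\begin{align}
X_j(s)&=e_{\alpha,j}^\top(\Sigma_j+s)^{-1}e_{\beta,j},\label{defX}\\
Y_j(s)&=e_{\alpha,j}^\top Q_j(Me_{\beta,j+1}-s\,e_{\beta,j-1})+e_{\beta,j}^\top Q_j(Me_{\alpha,j+1}-s\,e_{\alpha,j-1})\nonumber\\
&\qquad+s\,e_{\alpha,j}^\top Q_jM^{(1)}Q_je_{\beta,j}.\label{defY}
\end{align}
By Lemma \ref{lemFact}, the last term of $Y_j$ vanishes unless the obstacle is hard and $j=1$.

\begin{proposition}\label{prData}
Two obstacles with the same signal for $(\alpha,\beta)$ have the same type, and the same functions $X_j$, $Y_j$ for all $j$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemLog}, they have the same function $F=F_{\alpha\beta}$. The value $F(0,0)$ is $\m(1,1)>0$ in the soft case and $0$ in the hard case, so the types agree.

Fix $j$ and $s\ne0$ such that $Q_j$ exists, and take $\tau=s^{-1}k^{-2j}$ with $k\neq0$ small. Write $\tau E^2=L_\le+L_>$, where the two terms act on the blocks $l\le j$ and $l>j$ respectively. Put
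\[
\begin{array}{l}
M'=M(k)(I+L_>M(k))^{-1}=M(k)-s^{-1}k^2M\pi_{j+1}M+O(k^3),\\[4pt]
B=L_\le^{-1}=s\sum_{l\le j}k^{2(j-l)}\pi_l,\qquad\mathcal Q=(B+M'_{\le j})^{-1}.
\end{array}
\]
The operators $M'$ and $\mathcal Q$ are symmetric and holomorphic at $k=0$, and $\mathcal Q=Q_j-kQ_jM^{(1)}Q_j+O(k^2)$. From $I+\tau E^2M(k)=(I+L_\le M')(I+L_>M(k))$ we get
\[
M(k)(I+\tau E^2M(k))^{-1}=M'(I+L_\le M')^{-1}=M'-M'\mathcal QM'.
\]
The rows $l\le j$ of this operator are those of $B\mathcal QM'$, and its restriction to the blocks $l\le j$ is $B-B\mathcal QB$. Next, we have $k^{-j}Ee_\alpha=sB^{-1}\xi_\alpha+\zeta_\alpha$ with
\[
\xi_\alpha=\sum_{l\le j}k^{j-l}e_{\alpha,l},\qquad\zeta_\alpha=\sum_{l>j}k^{l-j}e_{\alpha,l}.
\]
Inserting this in (\ref{defF}) gives the exact identity
\begin{equation}\label{exact}
\begin{aligned}
\tau F(k,\tau)=\sum_{l\le j}e_{\alpha,l}^\top e_{\beta,l}&-s\,\xi_\alpha^\top\mathcal Q\,\xi_\beta+\xi_\alpha^\top\mathcal QM'\zeta_\beta+\xi_\beta^\top\mathcal QM'\zeta_\alpha\\
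&+s^{-1}\zeta_\alpha^\top(M'-M'\mathcal QM')\zeta_\beta .
\end{aligned}
\end{equation}
The right hand side is holomorphic at $k=0$ and equals
\[
\sum_{l\le j}e_{\alpha,l}^\top e_{\beta,l}-sX_j(s)+kY_j(s)+O(k^2).
\]
The first sum does not depend on the obstacle, which proves the claim.
\end{proof}

\section{Determination of the obstacle}\label{secDet}

\subsection{Effect of a conformal map}

For a harmonic polynomial $p$, let $U_p$ be the harmonic function in $\Om$, of finite energy near $\Gamma$, which satisfies the homogeneous boundary condition and
\[
U_p=p+c\log(r/R)+o(1)\quad\mbox{at infinity, for some }c\in\C .
\]
This function is unique. Indeed, in the soft case the difference of two solutions is a multiple of the Green's function $\log(r/\gamma)+o(1)$, where the capacity $\gamma$ of $\overline\D$ is smaller than $R$. In the hard case, $c=0$ by conservation of the flux.

The function $U_p$ is obtained by subtracting from $p$ the single layer potential of $(S_0^0)^{-1}p$, or by adding to $p$ the double layer potential of $(N_0^0|_{H_1})^{-1}\partial_\nu p$. Expanding the logarithmic kernel, we find in both cases, for large $r$,
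\begin{equation}\label{laurent}
U_p=p+\frac{\m(p,1)}{2\pi}\log\frac rR-\frac1{4\pi}\sum_{l\ge1}\frac1l\Big(\m(p,z^l)\,z^{-l}+\m(p,\bar z^l)\,\bar z^{-l}\Big).
\end{equation}

Both boundary conditions are preserved by conformal bijections between exteriors of obstacles. For the Dirichlet condition, this holds because such maps extend to homeomorphisms of the closures. For the Neumann condition, it follows from the conformal invariance of the weak formulation.

\begin{lemma}\label{lemConf}
Let $\D$, $\tilde\D$ have the same type. Let $\phi:\Om\to\tilde\Om$ be a conformal bijection such that $\phi(z)=z+\delta z^{-n}+O(z^{-n-1})$ at infinity, with $n\ge1$. Then $\tilde\m-\m$ vanishes on $h_l\times h_{l'}$ if $l+l'\le n$. If $l+l'=n+1$ and $l,l'\ge1$, its matrix on $h_l\times h_{l'}$ is
\begin{equation}\label{hankel}
c_{ll'}\begin{pmatrix}\re\delta&\im\delta\\ \im\delta&-\re\delta\end{pmatrix},\qquad c_{ll'}=\frac{4\pi}{2^{n+1}(l-1)!\,(l'-1)!}.
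\end{equation}
\end{lemma}

\begin{proof}
Let $0\le l\le n$. Since $\phi(z)=z(1+\delta z^{-n-1}+O(z^{-n-2}))$, formula (\ref{laurent}) gives
\[
\tilde U_{z^l}\circ\phi=\tilde U_{z^l}+l\delta z^{l-n-1}+O(r^{\max(l,1)-n-2}).
\]
The last two terms tend to zero at infinity. By uniqueness, the left hand side is therefore $U_{z^l}$. We now compare the coefficients in (\ref{laurent}). The form $\tilde\m-\m$ vanishes on $(z^l,z^{l'})$ and on $(z^l,\bar z^{l'})$ if $l+l'\le n$. If $l\ge1$ and $l+l'=n+1$, then
\[
(\tilde\m-\m)(z^l,z^{l'})=4\pi ll'\delta,\qquad(\tilde\m-\m)(z^l,\bar z^{l'})=0.
\]
Both forms are real, so taking real and imaginary parts ends the proof.
\end{proof}

\begin{proposition}\label{prRigid}
Let $\D$, $\tilde\D$ have the same signals for two pairs satisfying Assumption \ref{ass}. If there is a conformal bijection $\phi:\Om\to\tilde\Om$ with $\phi(z)=z+O(1/z)$ at infinity, then $\D=\tilde\D$.
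\end{proposition}

\begin{proof}
The types agree by Proposition \ref{prData}. In the hard case, $e_{\alpha,1}=(1,i\sqrt2\,\bt_\alpha)$ and $\Sigma_1=\operatorname{diag}(|\D|,\Sigma')$ with $\Sigma'$ negative definite. So $-|\D|$ is the only negative pole of $X_1$, and $|\D|=|\tilde\D|$. Thus in both cases $\tilde M-M$ is the matrix of $\tilde\m-\m$.

Suppose that $\phi$ is not the identity. Then $\phi(z)=z+\delta z^{-n}+O(z^{-n-1})$ with $n\ge1$ and $\delta\ne0$. For $l+l'=n+1$ and $l,l'\ge1$, Lemma \ref{lemConf} gives
\begin{equation}\label{pairing}
e_{\alpha,l}^\top(\tilde M-M)e_{\beta,l'}=2\,i^{n+1}c_{ll'}\re\big(\delta e^{-i(l\alpha+l'\beta)}\big).
\end{equation}
We claim that $\re(\delta e^{-i(n+1)\sigma})=0$.

Assume first that $n=2j-1$. Then $M_{\le j}$ and $\tilde M_{\le j}$ differ only in the block $(j,j)$, so $\tilde\Sigma_j-\Sigma_j=\pi_j(\tilde M-M)\pi_j$. The coefficient of $s^{-2}$ in the expansion of $X_j$ at infinity is $-e_{\alpha,j}^\top\Sigma_je_{\beta,j}$. Therefore (\ref{pairing}) vanishes for $l=l'=j$, which is the claim.

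Assume now that $n=2j$. Then $Q_j=\tilde Q_j$, and $\pi_l(\tilde M-M)\pi_{j+1}=0$ for $l<j$. Let us check that the last term of (\ref{defY}) is the same for the two obstacles. Only the hard case with $j=1$ has to be considered. There this term equals
\[
\frac{i\sqrt2\,s}{|\D|+s}\;\mu^\top(\Sigma'+s)^{-1}(\bt_\alpha+\bt_\beta),
\]
where $\mu\in\C^2$ contains the entries of $M^{(1)}$ on $h_0\times h_1$. The other terms of $Y_1$ have no pole at $s=-|\D|$, because $Me_{\alpha,2}$ and $Me_{\beta,2}$ have no component on $h_0$. Comparing the residues, we obtain $(\tilde\mu-\mu)^\top(\Sigma'-|\D|)^{-1}\bt_\sigma=0$. The second pair gives the same relation with $\sigma'$, and so $\mu=\tilde\mu$. In all cases, the equality $Y_j=\tilde Y_j$ now reads
\begin{equation}\label{even}
e_{\alpha,j}^\top(\Sigma_j+s)^{-1}(\tilde M-M)e_{\beta,j+1}+e_{\beta,j}^\top(\Sigma_j+s)^{-1}(\tilde M-M)e_{\alpha,j+1}=0.
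\end{equation}
Multiply by $s$, let $s\to\infty$ and use (\ref{pairing}). We get $\cos\eta\,\re(\delta e^{-i(n+1)\sigma})=0$, which proves the claim.

The claim also holds for $\sigma'$. Since $\sin((n+1)(\sigma-\sigma'))\ne0$, it follows that $\delta=0$, a contradiction.
\end{proof}

\subsection{Connected obstacles}

Let $\D$ be connected. By the Riemann mapping theorem, there is a conformal bijection
\[
\Psi:\{|w|>\gamma\}\to\Om,\qquad\Psi(w)=w+a_0+O(1/w),
\]
where $\gamma$ is the capacity of $\overline\D$. To apply Proposition \ref{prRigid}, it remains to recover $\gamma$ and $a_0$.

\begin{lemma}\label{lemCentre}
If two connected obstacles have the same signal for a pair with $\cos\eta\ne0$, then $\gamma=\tilde\gamma$ and $\re((a_0-\tilde a_0)e^{-i\sigma})=0$.
\end{lemma}

\begin{proof}
\emph{Sound soft obstacles.} The function $U_1$ is a multiple of
\[
\log|\Psi^{-1}(z)/\gamma|=\log(r/\gamma)-\re(a_0/z)+O(r^{-2}).
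\]
From (\ref{laurent}) we get $\m(1,1)=2\pi/\log(R/\gamma)$ and $\m(1,z)=a_0\,\m(1,1)$. The result follows from the formulas
\[
X_0(s)=(\m(1,1)+s)^{-1},\qquad Y_0(0)=2i\cos\eta\,\re(a_0e^{-i\sigma}).
\]

\emph{Sound hard obstacles.} Here we let $j\to\infty$. The Faber polynomials $P_l=z^l-la_0z^{l-1}+\dots$ are defined by $P_l(\Psi(w))=w^l+\sum_{l'\ge1}b_{ll'}w^{-l'}$. We have $U_{P_l}\circ\Psi=w^l+\gamma^{2l}\bar w^{-l}$. Let $\chi_p$ be the holomorphic part of $U_p-p$ near infinity. By (\ref{laurent}), $\m(p,p')=2i\oint\chi_p\,dp'$ for every holomorphic polynomial $p'$, the integral being taken over a large circle. Computing in the variable $w$, we obtain
\[
\m(P_l,P_{l'})=4\pi l'b_{ll'},\qquad\m(\overline{P_l},P_{l'})=-4\pi l\gamma^{2l}\delta_{ll'}.
\]
A Lipschitz Jordan curve is a quasicircle. So the strict Grunsky inequality holds \cite[\S9.4]{Pom}: there is $\kappa<1$ such that
\[
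\Big|\sum_{l,l'}l'b_{ll'}\xi_l\xi_{l'}\Big|\le\kappa\sum_ll\gamma^{2l}|\xi_l|^2
\]
for all finite sequences $(\xi_l)$. Consequently, with constants independent of the degree,
\begin{equation}\label{riesz}
-\m(p,\bar p)\asymp\sum_{l\ge1}l\gamma^{2l}(|\xi_l|^2+|\xi_l'|^2)\qquad\mbox{for }p=\sum_{l\ge1}(\xi_lP_l+\xi'_l\overline{P_l}).
\end{equation}

For $j\ge2$, the quadratic form of $-\Sigma_j$ is obtained by minimizing $-\m(p,\bar p)$ over the terms of degree less than $j$. By (\ref{riesz}), both eigenvalues of $-\Sigma_j$ are comparable to $j\gamma^{2j}(2^jj!)^{-2}$. For infinitely many $j$ we have $e_{\alpha,j}^\top e_{\beta,j}=2(-1)^j\cos(2j\eta)\ne0$. For these $j$, the function $X_j=\tilde X_j$ is non zero and tends to zero at infinity, so it has a pole. Hence $\Sigma_j$ and $\tilde\Sigma_j$ have a common eigenvalue. Letting $j\to\infty$ gives $\gamma=\tilde\gamma$.

Next, let $\Pi$ be the $\m$-orthogonal projector on the harmonic polynomials of degree at most $j$, modulo constants. At $s=0$, the vector $Q_jMe_{\beta,j+1}$ contains the coordinates of $\Pi p$, where
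\[
p=e_{\beta,j+1}\cdot h_{j+1}=\frac{i^{j+1}}{2^{j+1}(j+1)!}\big(e^{-i(j+1)\beta}z^{j+1}+e^{i(j+1)\beta}\bar z^{j+1}\big).
\]
Since $\Pi$ decreases the norm (\ref{riesz}), the coefficients of $z^j$ and $\bar z^j$ in $\Pi P_{j+1}$ are bounded uniformly in $j$. Hence the part of degree $j$ of $\Pi z^{j+1}$ is $((j+1)a_0+O(1))z^j+O(1)\bar z^j$. The product of $e_{\alpha,j}$ with the coordinates of $(\xi z^j+\xi'\bar z^j)/(2^jj!)$ equals $i^j(\xi e^{ij\alpha}+\xi'e^{-ij\alpha})$. Adding the first two terms of (\ref{defY}), we find
\[
Y_j(0)=2\,i^{2j+1}\cos((2j+1)\eta)\,\re(a_0e^{-i\sigma})+O(1/j).
\]
If $\cos((2j+1)\eta)$ tended to zero, we would have $e^{i(4j+2)\eta}\to-1$, hence $e^{2i\eta}=-1$, which is excluded. So $Y_j(0)=\tilde Y_j(0)$ for all $j$ implies the second claim.
\end{proof}

\noindent Under Assumption \ref{ass}, the lemma applied to both pairs gives $\gamma=\tilde\gamma$ and $a_0=\tilde a_0$. Then $\phi=\tilde\Psi\circ\Psi^{-1}$ satisfies the hypothesis of Proposition \ref{prRigid}. We have proved our main result.

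\begin{theorem}\label{thConnected}\textsc{(Connected obstacles) --}
Let two pairs of directions satisfy Assumption \ref{ass}. Let $\D$ and $\tilde\D$ be connected obstacles, each of them sound soft or sound hard. If they have the same signals for these two pairs, then $\D=\tilde\D$ and the boundary conditions coincide. In particular, this holds if they have the same echoes in two directions $\bt_\alpha$, $\bt_{\alpha'}$ with $\alpha-\alpha'\notin\pi\mathbb Q$.
\end{theorem}

\subsection{Obstacles with several components}

When $\D$ is not connected, $\Om$ has conformal moduli and the existence of $\phi$ is no longer automatic. The next lemma shows that finitely many entries of $M$ fix these moduli. It uses standard facts on compact Riemann surfaces and their function fields \cite{For}.

\begin{lemma}\label{lemModuli}
Let $\D$, $\tilde\D$ have the same type and at most $m$ components, and set $n=67m^2$. Assume that $\m=\tilde\m$ on $h_l\times h_{l'}$ whenever $l+l'\le n$. Then there is a conformal bijection $\phi:\Om\to\tilde\Om$ with $\phi(z)=z+O(z^{-n})$ at infinity.
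\end{lemma}

\begin{proof}
The domain $\Om\cup\{\infty\}$ is conformally equivalent to one bounded by analytic curves. Let $\mathcal X$ be its Schottky double. This is a compact Riemann surface of genus at most $m-1$ with an antiholomorphic involution $\iota$. The complement of the fixed points of $\iota$ has two components, $\Om\cup\{\infty\}$ and its mirror image.

For a real harmonic polynomial $p$ of degree $d\ge1$, extend $U_p$ to $\mathcal X$ by odd (soft) or even (hard) reflection. Then $\omega_p=\partial U_p$ is a meromorphic differential. Its only poles are $\infty$ and $\iota\infty$, and both have order $d+1$. In particular, $\omega_{\re z}$ has at most $2m$ zeros, counted with multiplicity. Define
\[
g_1=\frac{\omega_{\im z}}{\omega_{\re z}},\qquad g_2=\frac{\omega_{\re z^2}}{\omega_{\re z}},\qquad g_3=\frac{\omega_{\re z^{2m+2}}}{\omega_{\re z}} .
\]
These functions satisfy $g_a\circ\iota=\overline{g_a}$ for $a=1,2,3$. We have $g_1(\infty)=-i$ and $g_1(\iota\infty)=i$. At $\infty$ and $\iota\infty$, the function $g_2$ has simple poles and $g_3$ has poles of order $2m+1$. All the other poles come from zeros of $\omega_{\re z}$. Thus $\deg g_2\le4m$, and $\deg g_a\le8m$ for all $a$.

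We claim that $g_1,g_2,g_3$ generate the function field of $\mathcal X$. The subfield that they generate corresponds to a branched covering $\varpi:\mathcal X\to\mathcal X'$ through which they factor. Since $g_2$ has a simple pole at $\infty$, the map $\varpi$ is unramified there. Any other point of the fibre of $\varpi(\infty)$ is then a pole of $g_3$ of order at least $2m+1$, so it can only be $\iota\infty$. But $g_1$ separates $\infty$ from $\iota\infty$. Hence $\varpi$ has degree one, as claimed.

By (\ref{laurent}) and the hypothesis, $\tilde g_a=g_a\,(1+O(z^{-n-1}))$ near $z=\infty$. So the local map $\phi_0=\tilde g_2^{-1}\circ g_2$ satisfies $\phi_0(z)=z+O(z^{-n})$, and $g_a-\tilde g_a\circ\phi_0$ vanishes at $\infty$ to order at least $n-2m>64m^2$.

Consider the curve $\{(P,\tilde P)\in\mathcal X\times\tilde{\mathcal X}\,|\,g_2(P)=\tilde g_2(\tilde P)\}$. Let $\mathcal Z$ be the normalization of its irreducible component which contains the graph of $\phi_0$. The projections $\lambda:\mathcal Z\to\mathcal X$ and $\tilde\lambda:\mathcal Z\to\tilde{\mathcal X}$ have degree at most $4m$. Therefore $g_a\circ\lambda-\tilde g_a\circ\tilde\lambda$ has at most $2\cdot4m\cdot8m=64m^2$ poles. It has a zero of higher order, so it vanishes identically.

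It follows that $\lambda$ and $\tilde\lambda$ embed the function fields of $\mathcal X$ and $\tilde{\mathcal X}$ onto the same subfield. This yields a biholomorphism $\phi:\mathcal X\to\tilde{\mathcal X}$ with $\phi\circ\lambda=\tilde\lambda$. It extends $\phi_0$ and satisfies $\tilde g_a\circ\phi=g_a$. The holomorphic map $\tilde\iota\circ\phi\circ\iota$ satisfies the same three identities, so it equals $\phi$. Thus $\phi$ maps the fixed points of $\iota$ onto those of $\tilde\iota$. Since $\phi(\infty)=\infty$, it maps $\Om$ onto $\tilde\Om$.
\end{proof}

\begin{theorem}\label{thSeveral}\textsc{(Several components) --}
Let $m\ge1$. Consider $N\ge135\,m^2$ distinct directions such that $\alpha_1-\alpha_2\notin\pi\mathbb Q$. If two obstacles with at most $m$ components have the same relative scattering matrix $\mathscr B(k)$ for $k\in\mathcal I$, then they coincide and have the same boundary condition.
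\end{theorem}

\begin{proof}
The types agree by Proposition \ref{prData}. By Lemma \ref{lemLog}, the functions $F_{\alpha\beta}(k,0)=(Ee_\alpha)^\top M(k)Ee_\beta$ of the two obstacles agree for $\alpha,\beta\in\{\alpha_1,\dots,\alpha_N\}$. Let $d\le n=67m^2$. The coefficient of $k^d$ is a trigonometric polynomial of degree at most $d$ in each of the variables $\alpha$, $\beta$. Since $N\ge2n+1$, it is the same for the two obstacles for all $\alpha$, $\beta$. Its harmonics of orders $(l,l')$ with $l+l'=d$ give the matrix of $\m$ on $h_l\times h_{l'}$. So Lemma \ref{lemModuli} applies. We conclude by Proposition \ref{prRigid}, with the pairs $(\alpha_1,\alpha_1)$ and $(\alpha_2,\alpha_2)$.
\end{proof}

\subsection{The case of commensurable directions}

Consider finitely many pairs whose bisectors differ by rational multiples of $\pi$. After a rotation, all the bisectors belong to $(\pi/L)\mathbb Z$ for some integer $L\ge1$. For small $\varepsilon>0$, define
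\[
\D_\pm=\{r<1+\varepsilon(\cos L\vartheta\pm\sin2L\vartheta)\}.
\]
For each pair, the reflection $\vartheta\mapsto2\sigma-\vartheta$ maps $\D_+$ onto $\D_-$ and exchanges $\bt_\alpha$ and $\bt_\beta$. Hence the signal $f_{\alpha\beta}$ of $\D_+$ is the signal $f_{\beta\alpha}$ of $\D_-$. By reciprocity, we obtain the following result.

\begin{proposition}\label{prSharp}
For any finite family of pairs with commensurable bisectors, and for each boundary condition, there are two distinct convex obstacles with analytic boundaries which have the same signals for all $k>0$. Consequently, $\mathscr B(k)$, $k\in\mathcal I$, determines all connected obstacles if and only if $\alpha_n-\alpha_{n'}\notin\pi\mathbb Q$ for some $n,n'$.
\end{proposition}

\begin{remark}
In particular, a uniform circular array of any size fails to distinguish certain obstacles, whereas two directions at an angle of one radian distinguish all connected ones.
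\end{remark}

\section{Measurements in a single direction}\label{secOne}

\subsection{Sound soft obstacle}

We now measure only the echo $f_{00}$ in the direction $(1,0)$. It is unchanged if the obstacle is translated along the $x_2$ axis or reflected in the $x_1$ axis.

For a sound soft obstacle and $j\ge1$, let $\varsigma_j$ be the off-diagonal entry of the $2\times2$ matrix $\Sigma_j$. The quadratic form of $\Sigma_j$ is the minimum of $\m(p,\bar p)$ over the terms of degree less than $j$. Hence $\Sigma_j$ is invariant under translations of the obstacle. It does not depend on $R$ either, because minimizing over constants selects densities of zero mean. The reflection changes $\varsigma_j$ into $-\varsigma_j$.

\begin{theorem}\label{thSingle}\textsc{(One echo) --}
Let $\D$ be a connected sound soft obstacle such that $\varsigma_j\ne0$ for all $j\ge1$. Any connected obstacle with the same echo $f_{00}$ is sound soft, and is obtained from $\D$ by a translation along the $x_2$ axis, possibly composed with the reflection in the $x_1$ axis. The condition on $\D$ holds for a dense $G_\delta$ set of boundaries in the space of $\mathscr C^\infty$ embeddings of the circle.
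\end{theorem}

\begin{proof}
The second obstacle $\tilde\D$ is soft by Proposition \ref{prData}. After reflecting and translating it, we may assume that $\varsigma_1\tilde\varsigma_1\ge0$ and $\im a_0=\im\tilde a_0$. By Lemma \ref{lemCentre}, $\phi=\tilde\Psi\circ\Psi^{-1}=z+O(1/z)$. Suppose that $\phi(z)=z+\delta z^{-n}+O(z^{-n-1})$ with $\delta\ne0$. We write $e_l$ for $e_{0,l}$, which is a multiple of $(1,0)$ for $l\geq1$. As in the proof of Proposition \ref{prRigid}, we have $\re\delta=0$. It remains to prove that $\im\delta=0$.

If $n=1$, the expansion of $X_1$ at infinity determines $(\Sigma_1)_{11}$ and $(\Sigma_1^2)_{11}$, hence $\varsigma_1^2$. So $\varsigma_1=\tilde\varsigma_1$. By (\ref{hankel}), $\tilde\varsigma_1-\varsigma_1=c_{11}\im\delta$, and thus $\im\delta=0$.

If $n=2j$, then (\ref{even}) and (\ref{hankel}) give $((\Sigma_j+s)^{-1})_{12}\im\delta=0$. Since $\varsigma_j\ne0$, we get $\im\delta=0$.

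If $n=2j+1$ with $j\ge1$, we compare the coefficients of $k^2$ in (\ref{exact}). By Lemma \ref{lemConf}, $\pi_l(\tilde M-M)\pi_{l'}=0$ for $l\le j$ and $l'\le j+1$. So all the terms cancel except
\[
s^{-1}e_{j+1}^\top(\tilde M-M)e_{j+1}+2\,e_j^\top Q_j(\tilde M-M)e_{j+2}+s\,e_j^\top Q_j(\tilde M^{(2)}-M^{(2)})Q_je_j=0 .
\]
The first term is zero because $\re\delta=0$. The third one tends to zero as $s\to0$. Moreover, $\pi_l(\tilde M-M)\pi_{j+2}=0$ for $l<j$. In the limit we obtain $e_j^\top\Sigma_j^{-1}(\tilde M-M)e_{j+2}=0$. By (\ref{hankel}), this means $(\Sigma_j^{-1})_{12}\im\delta=0$, and again $\im\delta=0$. This contradiction proves that $\phi$ is the identity.

Finally, $\varsigma_j$ depends continuously on the embedding, so the condition $\varsigma_j\ne0$ is open. Take $z_0\in\D$. For small real $\varepsilon$, the map $z\mapsto z+i\varepsilon(z-z_0)^{1-2j}$ sends $\Om$ conformally onto the exterior of a smooth curve close to $\Gamma$. By Lemma \ref{lemConf}, it changes $\varsigma_j$ by $c_{jj}\varepsilon$. So the condition is also dense, and Baire's theorem applies.
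\end{proof}

\subsection{Penetrable inclusion}

Consider now the equation $\Delta u+k^2\rho\,u=0$ in $\R^2$, where $\rho\in L^\infty(\R^2,\R)$ is positive and $q=\rho-1$ has compact support. Signals are defined as before and are again real analytic in $k$. In \cite[\S3.3]{BCN}, it is asked whether the sign conditions on the contrast used there to prove discreteness of the non-scattering wavenumbers can be relaxed. For one direction in the plane, none is needed.

\begin{proposition}\textsc{(Penetrable inclusion) --}
If $q\not\equiv0$, then for every direction the zeros of the echo form a discrete, possibly empty, subset of $(0;+\infty)$. In particular, the relative scattering matrix cannot be null on an interval of wavenumbers.
\end{proposition}

\begin{proof}
Take $R$ larger than the diameter of $\operatorname{supp}q$. Let $\mathcal G_k$ be the convolution by $G_k^0$ on $L^2(\operatorname{supp}q)$, and set $E=\operatorname{diag}(k^l)$ and $W_kE=V_k$. By (\ref{addition}) and (\ref{split}), the Lippmann--Schwinger equation gives (\ref{defF}) with
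\[
M(k)=-k^2W_k^\top q\,(I-k^2\mathcal G_kq)^{-1}W_k .
\]
Suppose that the zeros of $f_{\alpha\alpha}$ accumulate in $(0;+\infty)$, and write $\bt=\bt_\alpha$. Lemma \ref{lemLog}, with $\tilde M=0$, gives $F_{\alpha\alpha}=0$. Expanding in $\tau$, we get $e_\alpha^\top(EM(k)E)^ne_\alpha=0$ for all $n\ge1$.

The mean value of $e_\beta e_{\beta+\pi}^\top$ over $\beta$ is the identity. Therefore these relations say that all the iterates of the kernel
\[
\mathcal K(\bo,\bo')=k^2\int q\,e^{ik(\bo'-\bo)\cdot\bx}\,d\bx+k^4I_q+O(k^5),\qquad I_q=\int q\,\mathcal G_0q\,d\bx>0,
\]
vanish at $(-\bt,\bt)$. Here kernels are composed using the normalized measure on the unit circle. The same property then holds for the first non zero Taylor coefficient of $\mathcal K$ in $k$.

The order $k^2$ gives $\int q=0$. At order $k^3$, the kernel is $i(\bo'-\bo)\cdot\boldsymbol b$ with $\boldsymbol b=\int q\,\bx$. Its first iterate gives $\bt\cdot\boldsymbol b=0$, and the second one then gives $|\boldsymbol b|^2=0$.

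At order $k^4$, the kernel is $I_q-\frac12\int q\,((\bo'-\bo)\cdot\bx)^2$. Choose axes in which $\int q\,\bx\bx^\top=\operatorname{diag}(a+t,a-t)$, and set $c=\cos2\alpha$ in these axes. The operator acts on the span of $(1,\sqrt2\cos2\vartheta)$ by the matrix
\[
A=\begin{pmatrix}I_q-a&-t/\sqrt8\\-t/\sqrt8&0\end{pmatrix}.
\]
It has the eigenvalues $(a\pm t)/2$ on $\sqrt2\cos\vartheta$ and $\sqrt2\sin\vartheta$, and it vanishes on the orthogonal complement of these four functions. Let $\mu_{\rm e}$ be the spectral measure of $A$ for the vector $(1,\sqrt2c)$, and let
\[
\mu_{\rm o}=(1+c)\,\delta_{(a+t)/2}+(1-c)\,\delta_{(a-t)/2}.
\]
The vanishing of the iterates means that $\mu_{\rm e}$ and $\mu_{\rm o}$ have the same moments of order $n\ge1$. So they agree on $\R\setminus\{0\}$.

If $t=0$, the measures are $\delta_{I_q-a}$ and $2\delta_{a/2}$. This forces $I_q=0$, which is false. So $t\ne0$, the matrix $A$ is invertible, and $\mu_{\rm e}$ has no atom at $0$.

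If $a\ne\pm t$, then $\mu_{\rm e}=\mu_{\rm o}$. The total masses give $c^2=1/2$. The eigenvalues of $A$ are then $(a\pm t)/2$, so that $I_q-a=a$. The first moments give $a-tc=a+tc$, a contradiction.

If $a=t$, then $\mu_{\rm e}=(1+c)\delta_t$. So $(1,\sqrt2c)$ is an eigenvector of $A$ for the eigenvalue $t$, and the second row of $A$ gives $c=-1/4$. The masses $1+2c^2=9/8$ and $1+c=3/4$ then differ. The case $a=-t$ is obtained by exchanging the axes.
\end{proof}

\subsection{Open questions}

Our arguments rely on the logarithmic branch point and on conformal maps, and they give no result in dimension three. They also rely on analytic continuation in $k$, and we have no stability estimate. Several questions remain in the plane. Do two directions suffice for any number of components? Can the genericity condition be removed from Theorem \ref{thSingle}? For penetrable inclusions we have proved detection only: do finitely many signals determine the coefficient $\rho$?

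\begin{thebibliography}{99}\small
\bibitem{APSS} G.S. Alberti, D. Poletti, S. Sanna, M. Santacesaria. Analytic inverse problems with finitely many random measurements. arXiv:2608.14324, 2026.
\bibitem{AR} G. Alessandrini, L. Rondi. Determining a sound-soft polyhedral scatterer by a single far-field measurement. \emph{Proc. Amer. Math. Soc.} 133, 2005.
\bibitem{Bell} S.R. Bell. Finitely generated function fields and complexity in potential theory in the plane. \emph{Duke Math. J.} 98, 1999.
\bibitem{BCN} A.-S. Bonnet-Ben Dhia, L. Chesnel, S.A. Nazarov. Non-scattering wavenumbers and far field invisibility for a finite set of incident/scattering directions. \emph{Inverse Problems} 31, 2015. arXiv:1410.8382.
\bibitem{CKL} D. Choi, J. Kim, M. Lim. Analytical shape recovery of a conductivity inclusion based on Faber polynomials. \emph{Math. Ann.} 381, 2021.
\bibitem{CD} T.J. Christiansen, K. Datchev. Low energy scattering asymptotics for planar obstacles. \emph{Pure Appl. Anal.} 5, 2023.
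\bibitem{CH} T.J. Christiansen, P.D. Hislop. Some remarks on resonances in even-dimensional Euclidean scattering. \emph{Trans. Amer. Math. Soc.} 368, 2016.
\bibitem{CK80} D. Colton, R. Kleinman. The direct and inverse scattering problems for an arbitrary cylinder: Dirichlet boundary conditions. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 86, 1980.
\bibitem{CK} D. Colton, R. Kress. \emph{Inverse acoustic and electromagnetic scattering theory}, 3rd ed. Springer, 2013.
\bibitem{CS} D. Colton, B.D. Sleeman. Uniqueness theorems for the inverse problem of acoustic scattering. \emph{IMA J. Appl. Math.} 31, 1983.
\bibitem{For} O. Forster. \emph{Lectures on Riemann surfaces}. Springer, 1981.
\bibitem{Har} S.I. Hariharan. Inverse scattering for an exterior Dirichlet problem. \emph{Quart. Appl. Math.} 40, 1982.
\bibitem{KLL} H. Kang, H. Lee, M. Lim. Construction of conformal mappings by generalized polarization tensors. \emph{Math. Methods Appl. Sci.} 38, 2015.
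\bibitem{KK} A. Kirsch, R. Kress. Uniqueness in inverse obstacle scattering. \emph{Inverse Problems} 9, 1993.
\bibitem{LP} P.D. Lax, R.S. Phillips. \emph{Scattering theory}. Academic Press, 1967.
\bibitem{LL} J. Li, H. Liu. Recovering a polyhedral obstacle by a few backscattering measurements. \emph{J. Differential Equations} 259, 2015.
\bibitem{LLO} T. Liimatainen, Y.-H. Lin, P. Ola. A Schiffer-type inverse obstacle problem for the planar Schr\"odinger equation with a single measurement. arXiv:2610.12206, 2026.
\bibitem{Maj} A. Majda. High frequency asymptotics for the scattering matrix and the inverse problem of acoustical scattering. \emph{Comm. Pure Appl. Math.} 29, 1976.
\bibitem{McL} W. McLean. \emph{Strongly elliptic systems and boundary integral equations}. Cambridge University Press, 2000.
\bibitem{Mel} R.B. Melrose. \emph{Geometric scattering theory}. Cambridge University Press, 1995.
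\bibitem{Pom} Ch. Pommerenke. \emph{Univalent functions}. Vandenhoeck \& Ruprecht, 1975.
\bibitem{Sim} B. Simon. \emph{Trace ideals and their applications}, 2nd ed. American Mathematical Society, 2005.
\end{thebibliography}

\end{document}
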